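\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\bC{\mathbb C}
\def\U{\mathcal U}
\def\Kn{{\rm Kn}}
\def\htop{h_{\rm top}}
\def\wh{\widehat}

\begin{document}

\title{Topological entropy and knot types of three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the topological entropy of every $C^\infty$ flow on a closed orientable three-manifold equals the exponential growth rate of the number of knot types of its closed orbits. Singularities are allowed, and no hyperbolicity or genericity is assumed. When the entropy is positive, any choice of one closed orbit of each knot type equidistributes towards the measures of maximal entropy. Thus Bowen's growth and equidistribution theorems, which fail for general smooth flows, hold in dimension three once closed orbits are counted up to isotopy. The growth formula also holds for braid types of surface diffeomorphisms and for transverse knot types of Reeb flows.
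\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For a hyperbolic flow, the closed orbits determine both the topological entropy and the measure of maximal entropy. A general smooth flow can have far too many closed orbits for such a statement to hold. In dimension three, however, each closed orbit is a knot, and we show that the excess disappears when isotopic orbits are identified.

Let $X$ be a vector field on a closed three-manifold $M$, with flow $\varphi_t$. Denote by $\Kn_T(X)$ the number of isotopy classes of knots in $M$ represented by closed orbits of minimal period at most $T$. Singularities are not counted as closed orbits.

\begin{thm}\label{thm.main}
Let $X$ be a $C^\infty$ vector field on a closed connected orientable three-manifold. Then $\Kn_T(X)$ is finite for every $T$, and
\[
\lim_{T\to\infty}\frac1T\log^+\Kn_T(X)=\htop(X).
\]
\end{thm}

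The singularities of $X$ may be degenerate and need not be isolated. After compactifying $\bR^3$, the theorem applies for instance to the Lorenz equations at all positive values of the parameters.

\subsection{Closed orbits and entropy}

Bowen \cite{Bow72a} proved that the closed orbits of a hyperbolic basic set grow at the rate $\htop$ and equidistribute towards the measure of maximal entropy (MME). In low dimensions the lower bound survives without uniform hyperbolicity. This is due to Katok \cite{Kat80} for surface diffeomorphisms; see \cite{LY12,LS19} for flows. Li and Liu \cite{LL26}, and independently Buzzi, Crovisier, Lima, Luo and Yang \cite{BCLLY}, recently treated $C^\infty$ three-dimensional flows with singularities and positive entropy. Such a flow has finitely many ergodic MMEs, and at least $Ce^{T\htop}/T$ closed orbits of period at most $T$.

There is no corresponding upper bound. Kaloshin \cite{Kal00} showed that arbitrarily fast growth of isolated periodic orbits is locally generic, and Asaoka \cite{Asa17} found the same growth in the analytic category. Known equalities therefore discard some orbits or change what is counted. Burguet \cite{Bur20} recovers the entropy of a $C^\infty$ surface diffeomorphism from the saddles whose exponents stay away from zero; see also \cite{LT26}. For Hamiltonian surface diffeomorphisms it is recovered from the bars of Floer homology that are not too short \cite{CGG}. Theorem~\ref{thm.main} takes every closed orbit into account and involves no threshold.

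\subsection{Knots in flows}

Birman and Williams \cite{BW83a,BW83b} began the study of closed orbits as knots. Franks and Williams \cite{FW85} proved that a smooth flow on $S^3$ with positive entropy has infinitely many knot types, and Ghrist \cite{Ghr97} found flows containing all of them. The closest quantitative result is due to Meiwes \cite{Mei23}. For a non-singular flow, he approximates the entropy by the growth of free homotopy classes of closed orbits in the complements of larger and larger links of closed orbits.

Homotopy classes in a fixed link complement do not see how the strands of an orbit cross each other. The knot type depends on these crossings, however close the strands are. Our main estimate shows that they carry no entropy. Write
\[
B(x,T,\delta)=\{y\in M:{\rm dist}(\varphi_t(x),\varphi_t(y))\le\delta\text{ for }0\le t\le T\}.
\]
Throughout the paper $M$ is closed, connected and oriented.

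\begin{theorema}\label{main.upper}
Let $X$ be a $C^\infty$ vector field on $M$ and let $\varepsilon>0$. There is $\delta>0$ such that, for all large $T$ and all $x\in M$, the closed orbits of period at most $T$ that meet $B(x,T,\delta)$ represent at most $e^{\varepsilon T}$ knot types.
\end{theorema}

In the other direction, passing from orbits to knot types loses no entropy, even for a coarser equivalence.

\begin{theorema}\label{main.lower}
Let $X$ be a $C^\infty$ vector field on $M$ and let $0<h<\htop(X)$. For all large $T$ there are at least $e^{hT}$ closed orbits $K$ of period at most $T$ such that the pairs $(M,K)$ are pairwise non-homeomorphic.
\end{theorema}

\subsection{Measures of maximal entropy}

Denote by $\mu_\gamma$ the invariant probability measure on a closed orbit $\gamma$. For each $T$, let $\mathcal K_T$ be a set of closed orbits of period at most $T$ containing exactly one orbit of each of the $\Kn_T(X)$ knot types. The choice of representatives is arbitrary.

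\begin{theorema}\label{main.equi}
Let $X$ be a $C^\infty$ vector field on $M$ with $\htop(X)>0$, and let $\mathcal N$ be a weak-$*$ neighborhood of the set of MMEs. The proportion of orbits $\gamma\in\mathcal K_T$ with $\mu_\gamma\notin\mathcal N$ tends to zero exponentially fast.
\end{theorema}

By \cite{LL26,BCLLY}, every limit of the measures $\frac1{\Kn_T(X)}\sum_{\gamma\in\mathcal K_T}\mu_\gamma$ is therefore a convex combination of finitely many ergodic MMEs. If the MME is unique, these measures converge to it.

\subsection{Surface diffeomorphisms and Reeb flows}

Two periodic orbits of a surface diffeomorphism have the same {\it braid type} if the mapping classes that the diffeomorphism defines relative to them are conjugate.

\begin{theorema}\label{main.braid}
The topological entropy of an orientation-preserving $C^\infty$ diffeomorphism of a closed connected oriented surface is the exponential growth rate of the number of braid types of its orbits of period at most $n$. The topological entropy of a $C^\infty$ Reeb flow on $M$ is the exponential growth rate of the number of transverse knot types of its closed orbits.
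\end{theorema}

All our counts have a subexponential error. We do not obtain an asymptotic equivalent of $\Kn_T(X)$, and we do not treat finite smoothness or non-orientable manifolds.

\subsection{Plan of the proof}

By Yomdin's reparametrization \cite{Yom87}, the orbits in a Bowen ball are described, up to an error $e^{-cT}$ with $c$ as large as we wish, by $e^{\varepsilon T}$ piecewise polynomial families. Real algebraic geometry then bounds the number of knot types of orbits whose strands stay further apart than this error. The use of Yomdin theory to count periodic orbits follows \cite{Bur20}.

The remaining orbits are treated by a structure theorem. Such an orbit winds around a shorter curve whose strands are well separated. A discrete Fourier expansion shows that it winds as a single cable, so two integers describe the pattern. Near singularities we rescale by the speed of the flow, following the method of Liao used in \cite{LL26}.

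For the lower bound we fix a link $L$ of closed orbits in a horseshoe. The itinerary of another orbit can be read from its homotopy class in $M\setminus L$. As in \cite{Mei23}, this uses the pairs of pants of Fried \cite{Fri83}. We then make the orbit spiral around each component of $L$. Spiralling is a Dehn filling, and it makes $L$ visible in the complement of the knot alone, as a union of short geodesics and short cusp slopes. Hence the knot type determines the itinerary up to polynomially many choices.

\subsection{Outline}

Part~\ref{part.upper} proves Theorem~\ref{main.upper}. In \S\,\ref{sec.loops} we attach a framed knot to an almost closed orbit, in \S\,\ref{sec.cables} we prove the structure theorem, and in \S\,\ref{sec.count} we count. Part~\ref{part.lower} proves Theorem~\ref{main.lower}. The link is built in \S\,\ref{sec.link} and recovered in \S\,\ref{sec.dehn}, and the proof ends in \S\,\ref{sec.lower}. Part~\ref{part.app} deduces the other results.

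\part{Knots in a Bowen ball}\label{part.upper}

\section{Almost closed orbits}\label{sec.loops}

Choose a positive global frame of $TM$ and the metric for which it is orthonormal, scaled so that $|X|\le1$. Let $\wh X:M\to\bR^3$ give the coordinates of $X$ in this frame. Embed $M$ isometrically in a Euclidean space and extend $X$ to a smooth compactly supported field there. Let $\kappa\ge1$ be a Lipschitz constant for $X$ and $\wh X$, and put $\tau_0=1/(100\kappa)$. By Gronwall's inequality, every orbit $c$ satisfies
\begin{equation}\label{eq.straight}
|\dot c(t+u)-\dot c(t)|\le\tfrac18|\dot c(t)|,\qquad |c(t+u)-c(t)|\ge\tfrac12|u|\,|\dot c(t)|\qquad(|u|\le10\tau_0).
\end{equation}
The large constant $\Omega$ in the next definition is fixed in Lemma~\ref{lem.close}.

\begin{dfn}
Let $\eta>0$, $\xi\in S^2$ and $1\le\rho\le4$. An orbit segment $c|_{[0,p]}$ with $p\ge10\tau_0$ is an {\rm $(\eta,\xi)$-loop of quality $\rho$} if
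\begin{enumerate}
\item[\rm(L1)] $|c(p)-c(0)|\le\rho\eta$;
\item[\rm(L2)] $|c(t')-c(t)|\ge\Omega\eta/\rho$ whenever $t,t'\in[0,p]$ and $\tau_0\le t'-t\le p-\tau_0$;
\item[\rm(L3)] $|\wh X(c(t))\times\xi|\ge\Omega\eta/\rho$ for all $t\in[0,p]$.
\end{enumerate}
\end{dfn}

Fix a smooth function $\beta$ equal to $1$ near $0$ and to $0$ on $[\tau_0/2,\infty)$. The formula
\[
t\mapsto c(t)+\beta(t)\big(c(t+p)-c(t)\big),\qquad 0\le t\le p,
\]
defines a smooth closed curve. Let $\bar c:\bR/p\bZ\to M$ be its nearest point projection to $M$.

\begin{lem}\label{lem.close}
There is $C_0\ge1$, depending only on $X$, such that the following hold for every loop if $\Omega$ is large enough.
\begin{enumerate}
\item[\rm(1)] The curve $\bar c$ is within $C_0\eta$ of $c$ in the $C^2$ norm.
\item[\rm(2)] Its tangent makes an angle $O(1/\Omega)$ with $X$ and is never parallel to $\xi$.
\item[\rm(3)] It is embedded, and its normal discs of radius $10C_0\eta$ are pairwise disjoint.
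\end{enumerate}
\end{lem}
\begin{proof}
By (L1), each derivative of $c(t+p)-c(t)$ is $O(\eta)$ on $[0,\tau_0]$. This gives (1), and (2) follows from (L3). Parameters at cyclic distance at least $\tau_0$ have images at distance at least $(\Omega/4-2C_0)\eta$. On a parameter interval of length $\tau_0$, the tangent stays in a narrow cone by \eqref{eq.straight}, and the curvature is $O(1/|X|)=O(1/(\Omega\eta))$. This gives (3).
\end{proof}

We fix such an $\Omega\ge3$. The normal component of $\xi$ frames $\bar c$, so each loop has an oriented {\it framed knot type}. This type is constant along any path of $(\eta,\xi)$-loops of quality $4$.

We use the same definitions for $\kappa$-Lipschitz affine vector fields on $\bR^3$, with the standard frame. The field may then vary along the path. In the rest of this part, $C$ denotes constants independent of $T$ and of the orbit.

\section{Companions and cables}\label{sec.cables}

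In this section $T$ is large, and $\gamma$ is a closed orbit of minimal period $\tau\le T$ and maximal speed $s$. Its speed is everywhere at least $se^{-\kappa T}$. Fix a $T^{-2}$-dense set $\Xi_T\subset S^2$ with $O(T^4)$ points, and a constant $b\ge5\kappa$.

\subsection{The companion loop}

\begin{lem}\label{lem.companion}
There are $\xi\in\Xi_T$, an integer $k\ge1$ and a power $\eta$ of $2$ with
\[
\tfrac12se^{-bT}\le\eta\le se^{-(b-3\kappa)T}
\]
such that, for $p=\tau/k$:
\begin{enumerate}
\item[\rm(1)] $|\wh X\times\xi|\ge T^{-2}|X|$ along $\gamma$;
\item[\rm(2)] $|\gamma(t+jp)-\gamma(t)|\le\eta$ for all $t\in\bR$ and $j\in\bZ$;
\item[\rm(3)] $\gamma|_{[0,p]}$ is an $(\eta,\xi)$-loop of quality $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Along $\gamma$, the vectors $\pm\wh X/|X|$ trace two curves of length at most $\kappa T$. Their $3T^{-2}$-neighborhood has area $O(1/T)$, so some $\xi\in\Xi_T$ satisfies (1). Then (L3) holds for every $\eta$ in the stated range.

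The function $d(u)=\max_t|\gamma(t+u)-\gamma(t)|$ is even, subadditive and $\tau$-periodic. By \eqref{eq.straight},
\begin{equation}\label{eq.d}
\tfrac12s|u|\le d(u)\le s|u|\qquad(|u|\le10\tau_0).
\end{equation}
Call $(k,\eta)$ {\it admissible} if it satisfies (2). If moreover $\eta<2s\tau_0$, then $p>10\tau_0$, since otherwise a multiple of $p$ would lie in $[5\tau_0,10\tau_0]$.

Suppose that such a pair violates (L2) with $\rho=1$. Then $|\gamma(t+u)-\gamma(t)|<\Omega\eta$ for some $t$ and some $u\in[\tau_0,p-\tau_0]$. Apply Gronwall's inequality over a time $p$, and then (2). This gives
\[
d(u)\le\eta_1:=(\Omega e^{\kappa p}+2)\eta .
\]
By Dirichlet's principle, $ju=ip+u'$ for some integers $i$ and $1\le j\le p/\tau_0+1$, with $|u'|<\tau_0$. Then $d(u')\le j\eta_1+\eta$, so $s|u'|\le4j\eta_1$ by \eqref{eq.d}. The number $u''=ip/j=u-u'/j$ therefore lies in $(0,p)$ and satisfies $d(u'')\le5\eta_1$.

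The subgroup of $\bR/\tau\bZ$ generated by $p$ and $u''$ is cyclic of order $k'\ge2k$, and $d\le6j\eta_1$ on it. So $(k',\eta')$ is admissible for a power $\eta'$ of $2$ with
\[
\eta\le\eta'\le CTe^{\kappa\tau/k}\eta .
\]

Start from $k=1$ and a power of $2$ in $[\frac12se^{-bT},se^{-bT}]$, and repeat this step as long as (L2) fails. Since $k$ at least doubles, $O(\log T)$ steps multiply $\eta$ by at most $e^{2\kappa T}(CT)^{O(\log T)}\le e^{3\kappa T}$. Throughout these steps $\eta<2s\tau_0$, hence $k\le T/(10\tau_0)$. So the process stops within the stated range.
\end{proof}

We call the loop $c=\gamma|_{[0,p]}$ the {\it companion} of $\gamma$.

\subsection{The pattern is a cable}

\begin{pro}\label{pro.cable}
If $b$ is large enough, depending only on $X$, then $\gamma$ is isotopic to the $(k,l)$-cable of the framed knot $\bar c$ for some integer $|l|\le CT^3$.
\end{pro}
\begin{proof}
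Divide all lengths by $s$, and keep the letter $\eta$ for $\eta/s$. The geometry of $M$ and the derivatives of $X$ remain uniformly bounded, and the speed of $\gamma$ lies in $[e^{-\kappa T},1]$. We write $\Theta$ for quantities $e^{CT}$ in which $C$ depends only on $X$, and not on $b$. We take $b$ so large that each product $\Theta\eta$ below tends to zero. Note that $k\le\Theta$.

\medskip\noindent Step 1: Tubular coordinates.

The normal exponential map and the framing give coordinates $(t,z)\in\bR/p\bZ\times\bR^2$ around $\bar c$. They are non-singular for $|z|\le1/\Theta$ and injective on the thin tube $|z|\le10C_0\eta$. By Lemma~\ref{lem.companion}(2), $\gamma$ is a closed $k$-braid in the thin tube. It is the graph of a $\tau$-periodic function $z(t)$.

By Lemma~\ref{lem.companion}(1), the normal frame turns at the rate $O(T^2)$. Write $X=a\,\partial_t+V\cdot\partial_z$. On the thin tube, $a$ is close to $1$ and
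\[
V=O(T^2\eta),\qquad \partial_zV=O(T^2),\qquad \partial_za=O(\Theta).
\]
Thus the equation $dz/dt=V/a$ has Lipschitz constant $O(T^2)$ there. For $k\ge2$, the vector $z(t+p)-z(t)$ consequently makes $l=O(T^3)$ turns as $t$ runs over $[0,\tau]$. It remains to show that the braid is a torus braid. This is clear for $k\le2$, so let $k\ge3$.

\medskip\noindent Step 2: One Fourier mode dominates.

The holonomies between normal discs over times at most $\tau$ are defined for $|z|\le1/\Theta$ and have $C^2$ norm at most $\Theta$. Fix $t$. Put $z_j=z(t+jp)$ for $j\in\bZ/k\bZ$, and $D=\max|z_i-z_j|$, so that $0<D\le C\eta$. Let $B$ be the derivative at $z_0$ of the holonomy over one period $p$. Then
\[
z_{j+1}=z_1+B(z_j-z_0)+O(\Theta D^2).
\]
For $\omega^k=1$, let $\wh z(\omega)=\frac1k\sum_j\omega^{-j}z_j\in\bC^2$. Summing the last identity gives
\begin{equation}\label{eq.eigen}
(B-\omega)\wh z(\omega)=O(\Theta D^2)\qquad(\omega\ne1).
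\end{equation}

Call $\omega\neq1$ {\it resonant} if it is within $1/k$ of an eigenvalue of $B$. For the other roots $\omega\ne1$ we have $\|(B-\omega)^{-1}\|\le\Theta$, so $\wh z(\omega)=O(\Theta D^2)$. By Fourier inversion there must be a resonant root. Distinct roots are at least $4/k$ apart, and $B$ is a real $2\times2$ matrix. Hence the resonant roots form one set $\{\omega_0,\bar\omega_0\}$, possibly reduced to $\{-1\}$, and $|\wh z(\omega_0)|\ge D/5$. This set does not depend on $t$, because the coefficients are continuous in $t$. Let $y_j=y(t+jp)$ be the sum of the resonant terms in $z_j=\sum_\omega\omega^j\wh z(\omega)$.

\medskip\noindent Step 3: The braid $z$ is isotopic to $y$.

Fix $i\ne0$ and put $w_j=z_{j+i}-z_j$. Then $w_{j+1}=Bw_j+O(\Theta D|w_j|)$ and $\wh w(1)=0$. As in Step 2, the non-resonant coefficients of $w$ are $O(\Theta D\max_j|w_j|)$. The bound on holonomies also gives $\max_j|w_j|\le\Theta\min_j|w_j|$. Therefore
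\[
|w_j-(y_{j+i}-y_j)|\le\Theta D|w_j|<|w_j| .
\]
So no two strands meet during the straight-line homotopy from $z$ to $y$. In particular the $y_j$ are distinct, and $\omega_0$ is a primitive $k$-th root of unity.

\medskip\noindent Step 4: The braid $y$ is a torus braid.

We have $y(t+jp)=G_t(\omega_0^j)$, where $G_t:\bC\to\bR^2$ is the real linear map $\zeta\mapsto2\,{\rm Re}(\zeta\,\wh z(\omega_0))$. Moreover $G_{t+p}(\zeta)=G_t(\omega_0\zeta)$.

If $G_t$ were singular, $\wh z(\omega_0)$ would be a unit complex multiple of a real vector $v$ with $|v|\ge D/5$. The imaginary part of $(B-\omega_0)v$ would then have norm at least $2D/(5k)$, contradicting \eqref{eq.eigen}. So $G_t$ is invertible. In the polar decomposition $G_t=P_tO_t$, the positive factor $P_t$ is $p$-periodic and can be deformed to the identity. What remains is a rigidly rotating regular $k$-gon, that is, a torus braid. After contracting the coordinate $z$, all these isotopies take place in the thin tube.
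\end{proof}

We fix such a constant $b$ from now on.

\section{Counting companions}\label{sec.count}

\begin{lem}\label{lem.semialg}
Let $(c_u)_{u\in Q}$ be a continuous family of orbit segments on $[0,T]$, where $Q\subset\bR^d$ is a fixed semi-algebraic set. Let $N\ge2$. Suppose that $[0,T]$ is divided into at most $N$ intervals, on each of which the map
\[
(u,t)\mapsto\big(c_u(t),\wh X(c_u(t))\big)
\]
is within $\eta/10$ of a polynomial map of degree at most $N$. Then the $(\eta,\xi)$-loops of quality $2$ among the segments $c_u|_{[0,p]}$ have at most $N^C$ framed knot types, where $C$ depends only on $Q$.
\end{lem}
\begin{proof}
Let $\mathcal S$ be the set of $(u,p)\in Q\times[10\tau_0,T]$ for which the piecewise polynomial approximation satisfies (L1)--(L3) with $\rho=3$. It contains the parameters of all loops of quality $2$, and each of its points gives a loop of quality $4$. So the framed knot type is constant on each path component of $\mathcal S$.

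The set $\mathcal S$ is defined by $O(N^2)$ formulas of bounded length and degree $O(N)$, each with at most two quantified variables. After eliminating quantifiers, it is defined by $N^{O(1)}$ polynomials of degree $N^{O(1)}$ in $d+1$ variables. It therefore has $N^{O(1)}$ path components. For these two bounds see \cite[Chapters 14 and 7]{BPR}.
\end{proof}

We use Yomdin's reparametrization theorem for the time-one map in the following form; see \cite{Yom87,Gro87,Buz97}.

\begin{thm}\label{thm.yomdin}
For every $\varepsilon>0$ and $r\ge1$ there are $\delta,C>0$ with the following property. Each Bowen ball $B(x,T,\delta)$ is covered by the images of at most $Ce^{\varepsilon T}$ maps $\sigma:[0,1]^3\to M$ such that $(u,t)\mapsto\varphi_t(\sigma(u))$ has $C^r$ norm at most $C$ on $[0,1]^3\times[0,T]$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main.upper}]
Put $a=b+2\kappa$. Choose $r$ with $r\varepsilon>a+b$, and take $\delta$ from Theorem~\ref{thm.yomdin}. Parametrize each closed orbit under consideration so that $\gamma(0)\in B(x,T,\delta)$. There are polynomially many choices of $\xi$, $k$ and $l$. By Proposition~\ref{pro.cable}, it suffices to count the framed knot types of the companions for a fixed $\xi$.

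\medskip\noindent Case 1: $s\ge e^{-aT}$.

Here $\eta\ge\frac12e^{-(a+b)T}$, so $\eta$ takes $O(T)$ values. Divide the domain of each $\sigma$ into cubes of side about $e^{-\varepsilon T}$, and divide $[0,T]$ into intervals of the same length. On each product, the Taylor polynomial of degree $r-1$ has error $O(e^{-r\varepsilon T})$, which is less than $\eta/10$ for large $T$. Applying Lemma~\ref{lem.semialg} to each cube, we obtain at most
\[
CT\,e^{4\varepsilon T}\,(2Te^{\varepsilon T})^{C_1}
\]
types, where $C_1$ is an absolute constant.

\medskip\noindent Case 2: $s<e^{-aT}$.

Let $s'\in[s,2s)$ be a power of $2$, and use the chart $y\mapsto\exp_{\gamma(0)}(s'y)$ given by the frame. The orbit stays in $|y|\le T$. There the field is $v+By+O(s'T^2)$, with $|v|\le1$ and $\|B\|\le\kappa$, and the coordinate frame differs from the global frame by $O(s'T)$. By Gronwall's inequality, the orbit and its velocity differ from those of the affine solution
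\[
y(t)=\sum_{i\ge0}\frac{t^{i+1}}{(i+1)!}B^iv
\]
by $O(s'T^3e^{\kappa T})=o(\eta/s')$ on $[0,T]$. Hence this solution is an $(\eta/s',\xi)$-loop of quality $2$ on $[0,p]$, with the same framed knot type in the chart as the companion. All orientation-preserving embeddings of a ball in $M$ are isotopic, so this type determines the type in $M$.

The number $\eta/s'\ge\frac14e^{-bT}$ takes $O(T)$ values. Truncating the series at degree $CT$ gives the accuracy required by Lemma~\ref{lem.semialg}, with the parameter $u=(v,B)\in\bR^{12}$. So this case contributes at most $T^C$ types.

\medskip
The total is at most $e^{(C_1+5)\varepsilon T}$ for large $T$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\part{Knots in a horseshoe}\label{part.lower}

\section{A reference link}\label{sec.link}

\subsection{Affine horseshoes}

An {\it affine horseshoe} with $m$ symbols consists of an embedded square $R\subset M$ and $m$ disjoint embedded tubes. The $i$-th tube leaves the positive side of $R$ along a vertical strip $V_i$ and returns to the negative side along a horizontal strip $H_i$. The tubes carry a flow whose return maps $V_i\to H_i$ are affine, with linear part ${\rm diag}(2m,1/2m)$, and whose periodic points are interior to $R$.

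Let $W$ be a regular neighborhood of the square and the tubes, so that $H_1(W)=\bZ^m$. For a word $y$, let $V_y\subset R$ be the strip of points whose forward itinerary begins with $y$. If $y$ is not a proper power, we also write $y$ for the closed orbit with itinerary $y^\infty$.

\begin{lem}\label{lem.horseshoe}
Let $0<h<\htop(X)$. There are affine horseshoes with $m$ arbitrarily large, and numbers $t_0$ with $m\ge e^{ht_0}$, such that each closed orbit of word length $n$ is isotopic to a closed orbit of $X$ of period at most $nt_0$.
\end{lem}
\begin{proof}
By Ruelle's inequality, ergodic measures of positive entropy are hyperbolic. Katok's theorem for flows \cite{Kat80,LY12} then gives a horseshoe of entropy greater than $h$. This is a hyperbolic set without singularities that is a suspension of a transitive subshift of finite type. It has Markov families of arbitrarily small disjoint transverse rectangles \cite{Bow72b,BW83b}.

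Choose a rectangle $R$ so small that the orbits avoiding it contain a horseshoe of entropy greater than $h$. If some closed orbit of the first horseshoe has negative multipliers, keep one in the second. Leave $R$ along a fixed path, follow the second horseshoe, and return along a fixed path. For large $t_0$ this gives at least $e^{ht_0}$ first return branches of duration at most $t_0$. By inserting the negative orbit when necessary, we make all branches preserve the stable and unstable orientations. The knot type of a closed orbit depends only on the tubes and on its itinerary \cite{BW83b}, so we may replace the return maps by affine ones.
\end{proof}

For the rest of this part, orbits are those of the affine horseshoe.

\subsection{Spirals}\label{subsec.spiral}

Near a closed orbit $\gamma$ there are coordinates $(\vartheta,x,y)\in S^1\times\bR^2$ in which the flow is
\[
\dot\vartheta=1,\qquad\dot x=\alpha x,\qquad\dot y=-\alpha y .
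\]
Let $N_\gamma=\{|x|,|y|\le\varrho\}$, with $\varrho$ small. A {\it run} of $\gamma$ in an itinerary is a maximal subword that is also a subword of $\gamma^\infty$. An orbit enters $N_\gamma$ only during a long run. A much longer run produces one passage through $N_\gamma$, inside one quadrant. This passage crosses exactly once the annulus
\[
A_\gamma=\{|x|=|y|\le\varrho/2\}
\]
of that quadrant. Write $\partial A_\gamma=\gamma\cup\gamma'$. The longitude $\lambda_\gamma$ defined by $A_\gamma$ does not depend on the quadrant. The {\it twist} along $A_\gamma$ is the homeomorphism of $M\setminus(\gamma\cup\gamma')$ that cuts along $A_\gamma$, turns one side once in the $\vartheta$ direction, and reglues.

Consider finitely many disjoint solid tori $N_\gamma$, and an orbit that passes through each of them exactly once, during a very long run. {\it Lengthening the run of $\gamma$ by one period changes this orbit by the twist along $A_\gamma$}, up to an isotopy avoiding all the curves $\gamma$ and $\gamma'$.

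Indeed, the arcs outside the solid tori keep their itineraries. Orbit segments with a given itinerary form a convex family, and distinct orbits do not meet. So interpolation gives an isotopy of these arcs outside the solid tori. Inside $N_\gamma$, the function $|x|-|y|$ is monotone along the passage. The passage is thus determined up to isotopy by its winding in $\vartheta$, and this increases by one turn.

\subsection{Pairs of pants}

Let $m\ge10$. The symbols are ordered in two ways, by the positions of the $V_i$ and of the $H_i$. By the Erd\H{o}s--Szekeres theorem, there are four symbols $a,*,\diamond,b$ that form a monotone sequence for both orders. Reserve two further symbols, and let $\U'$ be the set of these two one-letter words. The remaining $m-6$ symbols are called {\it ordinary}. Fix $\ell\ge2$, and let $\U$ be the set of ordinary words of length $\ell$. Define the {\it blocks}
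\[
x_u=*\,u\,*\quad(u\in\U),\qquad x_u=\diamond\,u\,\diamond\quad(u\in\U').
\]

Number the elements of $\U\cup\U'$ by $i=1,2,\dots$. For the $i$-th element $u$, put
\[
p_u=u\,a\,x_vx_{v'}^{2i}\,a,\qquad q_u=u\,b\,x_vx_{v'}^{2i+1}\,b,
\]
where $v\ne v'$ are fixed elements of whichever of $\U,\U'$ does not contain $u$.

We now follow \cite{Fri83}. Write $p=p_u$ and $q=q_u$. Join by straight segments, in cyclic order, the four periodic points of $R$ with forward itineraries $p^\infty$, $(pq)^\infty$, $q^\infty$, $(qp)^\infty$. These segments lie in $V_{ua}$, $H_b$, $V_{ub}$, $H_a$ respectively. They bound a quadrilateral $Q_u\subset V_u$ containing $V_{u*}\cap H_*$ and $V_{u\diamond}\cap H_\diamond$.

The flow along $p$ carries the first side to the fourth, and the flow along $q$ carries the third side to the second. The union of $Q_u$ with these two bands of orbit segments is a pair of pants $S_u\subset W$, bounded by the closed orbits $p$, $q$ and $pq$.

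The surfaces $S_u$ with $u\in\U$ are embedded and pairwise disjoint. To see this, note that each of their words $p_u,q_u$ consists of $\ell$ ordinary symbols followed only by non-ordinary ones. So distinct occurrences of these words cannot overlap, and the bands avoid $\bigcup_{u\in\U}V_u$ at intermediate times. The same argument applies to the two surfaces indexed by $\U'$. Put
\[
L_0=\bigcup_{u\in\U}\partial S_u,\qquad L_0'=\bigcup_{u\in\U'}\partial S_u .
\]

Let $\mathbb F$ be the free group on generators $e_u$, $u\in\U$. Recording the signed crossings of a loop with the surfaces $S_u$ defines a homomorphism
\[
\theta:\pi_1(M\setminus L_0)\to\mathbb F .
\]
Let $\Phi$ be its abelianization. Define $\Phi':H_1(M\setminus L_0')\to\bZ^2$ in the same way from $\U'$.

We use the square $V_*\cap H_*$ as base point. Let $y$ be a word that begins and ends with $*$. The orbit segments from this square to itself with itinerary $y$ form a convex family. They avoid $L_0$, whose words do not contain $*$. So $y$ defines an element of $\pi_1(M\setminus L_0)$, and concatenation corresponds to multiplication. By construction, $\theta(x_u)=e_u$ for $u\in\U$.

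\subsection{The link}

By \S\,\ref{subsec.spiral}, there is $t_1$ with the following property. For each component $\gamma$ of $L_0\cup L_0'$, the classes of the words $*\gamma^t*$ with $t\ge t_1$ have the form $g_1g_2^{\,t}g_3$, with $g_1,g_2,g_3$ fixed. Call the following words {\it auxiliary}:
\[
**,\qquad *\,i\,*\ \text{ for each symbol }i,\qquad *\gamma^{t_1}*\ \text{ and }\ *\gamma^{t_1+1}*\ \text{ for }\gamma\subset L_0\cup L_0'.
\]
Let $\Gamma\subset\pi_1(M\setminus L_0)$ be generated by the auxiliary words and the blocks $x_u$, $u\in\U$. It contains $*\gamma^t*$ for all $t\ge t_1$. From now on, ``block'' refers only to $\U$.

The link $L$ consists of the following closed orbits:
\begin{itemize}
\item the components of $L_0$ and $L_0'$;
\item the orbits $x_u$ and $x_ux_v$, for distinct $u,v\in\U$;
\item three orbits $yz_1,yz_2,yz_3$ for each auxiliary word $y$.
\end{itemize}
The $z_i$ are non-empty products of blocks, depending on $y$. We choose them one after another, so that the three vectors $\Phi(yz_i)$ are primitive, affinely independent, and different from $\pm\Phi(\lambda_\gamma)$ for every component $\gamma$ chosen earlier.

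\begin{lem}\label{lem.homology}
The link $L$ has the following properties.
\begin{enumerate}
\item[\rm(H1)] The classes $\lambda_\gamma\in H_1(M\setminus L)$ are pairwise distinct up to sign, and each is sent to $1$ by some homomorphism to $\bZ$.
\item[\rm(H2)] For each component $\gamma$, the components of $L\setminus\gamma$ generate $H_1(W)$.
\item[\rm(H3)] Each component $\gamma$ has non-zero intersection number with an oriented surface in $W$ whose boundary lies in $L\setminus\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
On the components of $L_0$, the homomorphism $\Phi'$ takes the distinct primitive values $(1,2i)$, $(1,2i+1)$ and $(2,4i+1)$. On the components of $L_0'$, the homomorphism $\Phi$ takes values of the same form in two coordinates. These differ from $\Phi(x_u)$ and $\Phi(x_ux_v)$.

For $\gamma\subset L_0$, the vector $\Phi(\lambda_\gamma)$ has at most one non-zero coordinate, because the surfaces indexed by $\U$ are disjoint. Also $\Phi'(x_u)=0$. Together with the choice of the $z_i$, this proves (H1) and (H3).

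After any one component is deleted, the others still span all blocks and all auxiliary words in $H_1(W)$. The words $**$ and $*\,i\,*$ span $H_1(W)$, which proves (H2).
\end{proof}

The mapping class group of $(M,L)$ may be infinite. The next lemma shows that this does not matter.

\begin{lem}\label{lem.rigid}
Let $g$ range over the homeomorphisms of $M$ that preserve each component of $L$. Up to conjugation in $\mathbb F$, there are only finitely many homomorphisms $\psi=\theta\circ g_*|_\Gamma$.
\end{lem}
\begin{proof}
For each component $\gamma$ of $L\setminus(L_0\cup L_0')$, the element $\psi(\gamma)$ is conjugate to $\theta(\gamma)^{\pm1}$. We use the action of $\mathbb F$ on its Cayley tree, with translation length $\|\cdot\|$. If two non-trivial elements $Y,G$ have axes at distance $d>0$, then
\begin{equation}\label{eq.axes}
\|YG\|=\|Y\|+\|G\|+2d .
\end{equation}
Since $\|\psi(x_u)\|=1$ and $\|\psi(x_ux_v)\|=2$, the axes of the $\psi(x_u)$ meet pairwise. So they have a common vertex. After conjugation, $\psi(x_u)=e_u^{\pm1}$ for every $u$.

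Let $y$ be auxiliary. Put $Y=\psi(yz_1)\neq1$ and $G_i=\psi(z_1^{-1}z_i)$ for $i=2,3$. The lengths $\|Y\|$ and $\|YG_i\|$ do not depend on $g$. There are finitely many possibilities for $G_2$ and $G_3$. These two elements are independent in the abelianization, so their axes have no common end. By \eqref{eq.axes}, the axis of $Y$ is within bounded distance of both axes. It therefore passes within bounded distance of the identity. Hence $Y$, and with it $\psi(y)$, lies in a finite set.
\end{proof}

\section{Recovering the link from a knot}\label{sec.dehn}

\subsection{Special curves}

We use the prime and JSJ decompositions, and the fact that essential two-sided surfaces in Seifert manifolds are vertical or horizontal \cite{Hat}. We also use hyperbolization of atoroidal pieces and Mostow--Prasad rigidity \cite{Thu82}.

Fix a small universal constant $\ell_0<1$. Let $E$ be a compact oriented irreducible three-manifold bounded by a torus. A {\it special curve} of $E$ is one of the following curves in a hyperbolic JSJ piece:
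\begin{itemize}
\item a primitive closed geodesic of length at most $\ell_0$;
\item a simple curve on a cusp torus whose Euclidean length is at most $5$ times the systole of that torus, taken up to isotopy.
\end{itemize}
Every homeomorphism is isotopic to one that is isometric on the hyperbolic pieces, and so respects special curves.

Each cusp carries boundedly many special curves. By the Margulis lemma, each cusp and each special geodesic accounts for a definite volume. The total hyperbolic volume is bounded by a constant times the simplicial volume \cite{Thu82}. Consequently:
\begin{equation}\label{eq.special}
\text{if $E$ has simplicial volume at most $v$, it has $O(v)$ special curves.}
\end{equation}

The {\it normalized length} of a slope on a cusp is its length divided by the square root of the area of the torus. We need the following uniform Dehn filling theorem.

\begin{thm}[{\cite{HK08}; see also \cite{FPS22}}]\label{thm.HK}
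For every $r$ there is $B(r)$ with the following property. Fill at most $2r$ cusps of a finite-volume hyperbolic three-manifold along slopes of normalized length at least $B(r)$. Then the result is hyperbolic, and the cores of the filling are geodesics of length at most $\ell_0$.
\end{thm}

\subsection{Twisting makes the link special}

\begin{pro}\label{pro.dehn}
Let $L=\gamma_1\cup\dots\cup\gamma_r\subset W$ be the link of \S\,\ref{sec.link}. Let $A_i\subset W$ be disjoint annuli with $\partial A_i=\gamma_i\cup\gamma_i'$ that induce the longitudes $\lambda_{\gamma_i}$. Let $K\subset W$ be a knot that meets each $A_i$ once, transversely and in its interior. For $j\in\bZ^r$, let $K_j$ be obtained from $K$ by twisting $j_i$ times along each $A_i$.

There is $J$, depending only on $r$, such that the following holds for some $j\in\{0,\dots,J\}^r$. The exterior of $K_j$ is a connected sum $E\,\#\,N$, where $N$ is closed, $E$ is irreducible, and $L$ is isotopic in $E$ to a union of special curves, with at most one on each cusp.
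\end{pro}
\begin{proof}
Let $Z_0$ be the exterior of $K\cup\bigcup_i(\gamma_i\cup\gamma_i')$. The surface $P_i=A_i\cap Z_0$ is a pair of pants. Its boundary consists of longitudes $\lambda_i,\lambda_i'$ of $\gamma_i,\gamma_i'$ and a meridian $\mu$ of $K$.

\medskip\noindent Step 1: The boundary curves are not parallel.

We have $\mu\ne0$ in $H_1(Z_0)$. Otherwise some $2$-cycle of $M$ would meet $K$ once and avoid $L$, contradicting (H2). Moreover $\lambda_i-\lambda_i'=\pm\mu$, and $\mu$ vanishes in $H_1(M\setminus L)$. By (H1), the $2r+1$ classes $\lambda_i,\lambda_i',\mu$ are non-zero and pairwise distinct up to sign.

In particular each $P_i$ is incompressible. A maximal system of essential spheres can thus be chosen disjoint from the connected set $\partial Z_0\cup\bigcup P_i$. Hence $Z_0=Z\,\#\,N$, where $N$ is closed and $Z$ is irreducible and contains this set.

Put the JSJ tori of $Z$ in minimal position with respect to the $P_i$. They cut each $P_i$ into a smaller pair of pants, its {\it core}, and some essential annuli. These annuli are vertical in Seifert pieces. Fibers do not match across JSJ tori, so no two of the annuli are adjacent. Each boundary curve of $P_i$ is therefore either on the core, or joined to it by one vertical annulus, which we call its {\it leg}.

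\medskip\noindent Step 2: Every core lies in a hyperbolic piece.

Suppose that the core of $P_i$ lies in a Seifert piece $Y$. It is then horizontal, and every essential surface in $Y$ disjoint from it is parallel to it. By Step 1, no other $P_k$ meets $Y$. Since these other pants reach $K$, the curve $\mu\subset\partial P_i$ has a leg.

This leg and a meridian disc of $K$ form a disc in $A_i$ that compresses a boundary torus of $Y$. Compression gives a sphere $\Sigma\subset M\setminus L$. It avoids all the annuli $A_k$, and it meets $K$ in exactly two points, one on each side of $K\cap A_i$. For every $k\ne i$, there is thus an arc in $A_i\cup K\cup A_k\subset W$ from $\gamma_i$ to $\gamma_k$ that crosses $\Sigma$ once.

Consider the double cover of $M$, possibly disconnected, defined by intersection with $\Sigma$ modulo $2$. It is made of two copies of $M$ cut along $\Sigma$. By (H2), $W$ lifts to it. In the lift of $W$, the curve $\gamma_i$ lies in one copy and $L\setminus\gamma_i$ lies in the other.

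By (H2) again, $\gamma_i$ is homologous to a combination of the other components. The two copies are glued along spheres, so the Mayer--Vietoris sequence shows that $\gamma_i$ bounds in its own copy. It then has zero intersection number with every surface whose boundary lies in $L\setminus\gamma_i$. This contradicts (H3).

\medskip\noindent Step 3: Dehn filling.

The exterior of $K_j$ is obtained from $Z_0$ by filling the tori of $\gamma_i$ and $\gamma_i'$ along the slopes
\[
\mu_i\pm j_i\lambda_i,\qquad\mu_i'\mp j_i\lambda_i',
\]
where $\mu_i,\mu_i'$ are the meridians. The filling solid tori have central curves $\gamma_i$ and $\gamma_i'$. Let $E$ be the corresponding filling of $Z$.

Suppose first that $\lambda_i$ has no leg. By Step 2, its torus is a cusp of a hyperbolic piece. Normalize the cusp lattice so that $\lambda_i=1$ and $\mu_i=x+\sqrt{-1}\,y$ with $y>0$. The square of the normalized length of the filling slope is
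\[
\frac{(x\pm j_i)^2+y^2}{y}\ge2|x\pm j_i| .
\]
So at most $B(r)^2+1$ values of $j_i$ violate the hypothesis of Theorem~\ref{thm.HK}. The same holds for $\lambda_i'$. Take $J>2B(r)^2+2$, and choose each $j_i$ outside these exceptional values. All hyperbolic pieces then remain hyperbolic.

Suppose next that $\lambda_i$, or $\lambda_i'$, has a leg. Then it is the fiber of a Seifert piece. By Steps 1 and 2, this piece contains no other boundary torus of $Z$. By (H1), it has no exceptional fibers and its base is orientable. So it is $F\times S^1$ with $\chi(F)<0$. The filling slope meets the fiber once, so the filling caps one boundary circle of $F$, and the new base is not a disc.

It follows that all JSJ tori of $Z$ remain incompressible. Hence $E$ is irreducible, and its hyperbolic pieces are the fillings of those of $Z$.

\medskip\noindent Step 4: Each $\gamma_i$ is special.

If $\lambda_i$ has no leg, then $\gamma_i$ is a special geodesic by Theorem~\ref{thm.HK}. Otherwise the leg gives an isotopy from $\gamma_i$ to a curve on a cusp of the filled piece that contains the core of $P_i$. The legs are disjoint, so these isotopies can be performed simultaneously. By Step 1, they end on different cusps.

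In this filled piece, the boundary curves $\lambda_i$ and $\mu$ of the core are parabolic and belong to different cusps. We may conjugate them to
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\y&1\end{pmatrix},
\]
with orientations such that their product represents $(\lambda_i')^{\pm1}$. This product is either parabolic or homotopic to a central curve of the filling, which has length at most $\ell_0$. Its trace $2+xy$ thus has modulus less than $3$, and so $|xy|<5$.

Let $x_0$ and $y_0$ be shortest non-zero elements of the two cusp lattices, in the same normalization. The Shimizu--Leutbecher inequality gives $|x_0y_0|\ge1$. Hence
\[
\frac{|x|}{|x_0|}\le\frac{|xy|}{|x_0y_0|}<5,
\]
and $\gamma_i$ is a special curve.
\end{proof}

\section{Counting knots in the horseshoe}\label{sec.lower}

\begin{proof}[Proof of Theorem~\ref{main.lower}]
Choose $h<h'<\htop(X)$, and apply Lemma~\ref{lem.horseshoe} to $h'$. Take $m$ and $\ell$ so large that $m_0=\#\U=(m-6)^\ell$ satisfies
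\begin{equation}\label{eq.rate}
\log(m_0-2)>h\,(\ell+2)\,t_0 .
\end{equation}
Let $L=\gamma_1\cup\dots\cup\gamma_r$ be the link of \S\,\ref{sec.link}. All constants below may depend on these choices.

\medskip\noindent Step 1: The family of knots.

A {\it message} is a product of $n$ blocks in which each block differs from the two before it. There are at least $(m_0-2)^n$ messages. No component of $L$ has an itinerary made of blocks obeying this rule. So the runs of components of $L$ inside messages have bounded length.

Put $\sigma_i(t)=*\gamma_i^t*$ if $\gamma_i\subset L_0\cup L_0'$, and $\sigma_i(t)=\gamma_i^t$ otherwise. For a message $w$ and $j\in\{0,\dots,J\}^r$, consider the closed orbit
\[
K_{w,j}=\Pi_j\,w,\qquad\Pi_j=\sigma_1(t+j_1)\cdots\sigma_r(t+j_r).
\]
Apart from one long run of each $\gamma_i$, all its runs of components of $L$ are bounded independently of $w$, $j$ and $t$. Choose the solid tori $N_{\gamma_i}$ so thin that these short runs do not enter them. Then fix a large $t\ge t_1$.

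By \S\,\ref{subsec.spiral}, the knots $K_{w,j}$ are the twists of $K_{w,0}$. For each $w$, choose $j$ by Proposition~\ref{pro.dehn}. Write $K_w=K_{w,j}$, and write $E_w\,\#\,N_w$ for its exterior. The word of $K_w$ belongs to $\Gamma$.

The knot $K_w$ has a diagram in $W$ with $O(n^2)$ crossings, so its exterior has a triangulation with $O(n^2)$ simplices. Simplicial volume is additive under connected sums. By \eqref{eq.special}, $E_w$ has $O(n^2)$ special curves.

\medskip\noindent Step 2: The knot almost determines the link.

Consider all messages $w$ for which $(M,K_w)$ is homeomorphic to a given pair $(M,K_{w_0})$ by an orientation-preserving map. By uniqueness of the prime decomposition, $N_w\cong N_{w_0}$ as oriented manifolds, and there is an orientation-preserving homeomorphism $E_w\to E_{w_0}$ that respects meridians. Fix one for each $w$.

Up to isotopy, it carries $(\gamma_1,\dots,\gamma_r)$ to an $r$-tuple of special curves of $E_{w_0}$. There are $O(n^{2r})$ such tuples. If $w$ and $w'$ give the same tuple, there is a homeomorphism $g$ of $M$ that preserves each $\gamma_i$ and sends $K_w$ to $K_{w'}$.

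\medskip\noindent Step 3: The link almost determines the message.

In this situation $\theta(K_{w'})$ is conjugate to $\theta(g_*K_w)^{\pm1}$. By Lemma~\ref{lem.rigid}, a given $w$ leaves only boundedly many possibilities for this conjugacy class.

Now $\theta(K_{w'})=\theta(\Pi_{j'})\theta(w')$. The first factor lies in a fixed finite set. The second is a positive word of length $n$, which determines $w'$. The product has length at most $n+C$ and exponent sum at least $n-C$. It is therefore obtained from a cyclically reduced word by a conjugation of bounded length. So each conjugacy class accounts for $O(n)$ messages $w'$.

\medskip
Allowing orientation-reversing homeomorphisms at most doubles the size of a class. Thus the pairs $(M,K_w)$ fall into at least $(m_0-2)^n/(Cn^{2r+1})$ homeomorphism classes. By Lemma~\ref{lem.horseshoe}, each is represented by a closed orbit of $X$ of period at most $((\ell+2)n+C)t_0$. The theorem follows from \eqref{eq.rate}.
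\end{proof}

\part{Applications}\label{part.app}

\section{Entropy, equidistribution and braids}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Given $\varepsilon>0$, take $\delta$ from Theorem~\ref{main.upper}. For large $T$, the manifold is covered by at most $e^{(\htop(X)+\varepsilon)T}$ balls $B(x,T,\delta)$. Hence $\Kn_T(X)\le e^{(\htop(X)+2\varepsilon)T}$. Since $\Kn_T(X)$ is non-decreasing, it is finite for every $T$. The lower bound is Theorem~\ref{main.lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.equi}]
We may take $\mathcal N$ open. Metric entropy is upper semicontinuous for $C^\infty$ flows \cite{New89}. So the compact set of invariant measures outside $\mathcal N$ is covered by the interiors of finitely many closed convex sets $\mathcal V$ of probability measures, in which all invariant measures have entropy at most some $h_1\in[0,\htop(X))$. Choose $\varepsilon>0$ with $h_1+3\varepsilon<\htop(X)$, and take $\delta$ from Theorem~\ref{main.upper}.

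Let $n$ be large. Suppose that $x$ lies on a closed orbit $\gamma$ with period in $(n-1,n]$ and $\mu_\gamma\notin\mathcal N$. Then the empirical measure of $x$ over $[0,n]$ belongs to one of the sets $\mathcal V$.

An $(n,\delta)$-separated set of such points has at most $e^{(h_1+\varepsilon)n}$ elements. Otherwise we could average the empirical measures lying in one $\mathcal V$ and pass to a limit. The proof of the variational principle \cite[Theorem 8.6]{Wal} would then give an invariant measure in $\mathcal V$ with entropy greater than $h_1$.

The Bowen balls around a maximal separated set cover all these points. By Theorem~\ref{main.upper}, the orbits in question represent at most $e^{(h_1+2\varepsilon)n}$ knot types. Summing over $n$, we find that $O(e^{(h_1+2\varepsilon)T})$ orbits of $\mathcal K_T$ have their measure outside $\mathcal N$. On the other hand, $\#\mathcal K_T\ge e^{(h_1+3\varepsilon)T}$ for large $T$ by Theorem~\ref{thm.main}.
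\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.braid}]
For a surface diffeomorphism, take its suspension with constant roof $1$. In both settings $X$ is then non-singular and transverse to a plane field, namely the tangent planes of the fibers or the contact structure.

Case 2 in the proof of Theorem~\ref{main.upper} does not occur. If $\Omega$ is large, the isotopies of companions are transverse to the plane field, by Lemma~\ref{lem.close}(2). The same holds for their thin cables. It also holds for the isotopies in Proposition~\ref{pro.cable}, once the coordinate $z$ has been contracted enough. Thus the upper bound holds for transverse isotopy classes.

Transversely isotopic orbits of the suspension have the same braid type. Orbits with the same braid type, or the same transverse knot type, give homeomorphic pairs $(M,K)$. So Theorem~\ref{main.lower} gives the lower bound.
\end{proof}

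\end{document}
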